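\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\mat}[4]{\left[\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right]}

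\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}

\title[Boundary eigenforms are tilts of classical eigenforms]{Overconvergent eigenforms at the boundary of weight space are tilts of classical eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the cuspidal eigenforms among the characteristic $p$ overconvergent modular forms of Andreatta, Iovita and Pilloni, for odd $p$ and without assuming that the slope is finite. The non-ordinary eigenforms are exactly the tilts of sequences of classical weight two eigenforms with primitive nebentypus at $p$, and every one of them is a uniform limit of finite slope eigenforms of the same weight. Thus Jochnowitz's approximation question, which has a negative answer in characteristic zero, has a positive answer at the boundary. The eigenforms of infinite slope form a Cantor set; they have a common radius of overconvergence and coefficient fields of bounded degree over $\mathbb{F}_p((T))$. Under Taylor--Wiles type hypotheses, we deduce a necessary and sufficient condition at $p$ for a Galois representation in characteristic $p$ to come from an overconvergent eigenform.
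\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Andreatta, Iovita and Pilloni \cite{aip} constructed spaces of overconvergent modular forms over $\bbF_p((T))$, whose weights lie at the boundary of weight space, and raised the problem of recognizing the Galois representations that come from them. Here we determine the eigenforms in these spaces, including those of infinite slope, in terms of classical forms (Theorem \ref{main:tilt} below). From this we obtain the structure of the set of eigenforms (Corollary \ref{main:structure}) and, under hypotheses on the residual representation, a characterization of their Galois representations (Corollary \ref{main:galois}).

To our knowledge, earlier work at the boundary concerns only finite slope. Liu--Wan--Xiao \cite{lwx} and Diao--Yao \cite{dy} described the slopes, and Bellovin \cite{bellovin-coh, bellovin} proved that finite slope representations are trianguline, together with a converse under technical hypotheses. For infinite slope, two questions have been studied in characteristic zero, and both have quite different answers at the boundary:
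\begin{enumerate}
\item \emph{Which eigensystems are overconvergent?} In characteristic zero the condition is that $0$ be a Hodge--Tate--Sen weight. Under mild hypotheses, its necessity (Gouv\^ea's conjecture) was proved by Howe \cite{howe} and Pan \cite{pan}, and its sufficiency by Pan. This is a single analytic equation, so the eigenforms of a given weight typically move in families. At the boundary we find that they form a compact and totally disconnected set.
\item \emph{Is an eigenform of infinite slope a limit of eigenforms of finite slope?} This question is due to Jochnowitz. Coleman and Stein \cite{cs} showed that in characteristic zero some are and some are not (see also \cite{conti}). At the boundary we find that all are, and that the weight need not be varied.
\end{enumerate}

\subsection{Summary of results}\label{ss:results}
We fix an odd prime $p$ and a tame level $N \geq 5$ prime to $p$, and use the following notation:
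\begin{enumerate}
\item $\bfC$ is a complete algebraically closed extension of $\bbQ_p$, and $(\zeta_{p^n})_n$ is a compatible system of primitive $p^n$-th roots of unity in $\bfC$.
\item $L=\bfC^\flat$ is the tilt, so $\calO_L=\varprojlim_{x \mapsto x^p} \calO_\bfC/p$, and $\theta_n: \calO_L \rightarrow \calO_\bfC/p$ is the $n$-th projection.
\item $T=(\zeta_{p^n})_n-1 \in \calO_L$, and $v$ is the valuation with $v(T)=1$. The kernel of $\theta_n$ is generated by $T^{e_n}$, where $e_n=p^{n-1}(p-1)$.
\item $\kappa$ and $\chi_n$ are the characters of $1+p\bbZ_p$ with $\kappa(1+p)=1+T$ and $\chi_n(1+p)=\zeta_{p^n}$.
\item $S_k(\chi_n) \subset M_k(\chi_n)$ are the spaces of cusp forms and modular forms over $\bfC$ of weight $k$ and level $\Gamma_1(Np^{n+1})$ on which the diamond operators in $1+p\bbZ_p$ act by $\chi_n$.
\end{enumerate}
Every complete algebraically closed extension of $\bbF_p((T))$ is such a field $L$.

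\subsubsection{Forms at the boundary}
Let $V \subset \bbF_p[[q]]$ be the ring of functions on the ordinary Igusa tower over $X_1(N)_{\bbF_p}$, and $V^0$ the ideal of those vanishing at every cusp. For $g \in V$, let $\deg g$ be the largest order of a pole of $g$ at a supersingular point, normalized so that a local parameter on $X_1(N)_{\bbF_p}$ has order one. We write $V^0_{\leq d}$ for the subspace where $\deg \leq d$.

A series $f \in \calO_L[[q]]$ is an \emph{overconvergent cusp form of weight $\kappa$} if there is a constant $A \geq 1$ such that
\begin{equation}\label{eq:oc} f \bmod T^j \in V^0_{\leq Aj} \otimes_{\bbF_p} \calO_L/T^j \quad \textrm{for all } j \geq 1, \end{equation}
and $1+p\bbZ_p$ acts on $f$ by $\kappa$. This is the definition of \cite{aip}, written out on $q$-expansions and with all tame parts of the weight allowed. Indeed, the forms of loc.\ cit.\ are eigenfunctions on the completed Igusa tower over a region $|\mathrm{Ha}|^{A} \geq |T|$, and on such a region $T^jg$ is power-bounded exactly when $\deg g \leq Aj$.

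By an \emph{eigenform} we mean such an $f=\sum_{m \geq 1} a_mq^m$ with $a_1=1$ that is an eigenvector for all the Hecke operators $T_m$, including $T_p=U_p$. It has \emph{finite slope} if $a_p \neq 0$, \emph{infinite slope} if $a_p=0$, and is \emph{ordinary} if $v(a_p)=0$. We give $\calO_L[[q]]$ the $T$-adic topology, that is, the topology of uniform convergence of the coefficients.

\begin{maintheorem}\label{main:tilt}
Let $f=\sum_{m\geq 1} a_mq^m \in \calO_L[[q]]$ with $v(a_p)>0$. The following are equivalent:
\begin{enumerate}
\item $f$ is an eigenform.
\item $f$ is a limit of eigenforms of finite slope.
\item There is an $\epsilon>0$ such that, for every sufficiently large $n$, some normalized classical eigenform $f_n \in S_2(\chi_n)$ satisfies
\[ \theta_n(f) \equiv f_n \pmod{p^\epsilon}. \]
\end{enumerate}
Moreover, there are $\epsilon>0$ and $n_0$, depending only on $N$ and $p$, for which (3) holds for all such $f$ and all $n \geq n_0$, and for which every non-ordinary normalized eigenform in $S_2(\chi_n)$, $n \geq n_0$, occurs as $f_n$ for some $f$.
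\end{maintheorem}

\begin{remark}
Since $\theta_{n+1}(x)^p=\theta_n(x)$, the classical forms in (3) satisfy
\[ a_m(f_{n+1})^p \equiv a_m(f_n) \pmod{p^\epsilon} \quad \textrm{for all } m, \]
and $f$ is recovered from them by tilting. In particular, every non-ordinary eigenform in $S_2(\chi_n)$, $n \geq n_0$, belongs to an infinite chain of such congruences.
\end{remark}

\begin{remark}
The ordinary eigenforms are finite in number and belong to Hida theory. We leave them out of Theorem \ref{main:tilt} so as not to have to separate them from Eisenstein series. No hypothesis is made on the residual representation.
\end{remark}

\begin{maincorollary}\label{main:structure}
There is a constant $C$, depending only on $N$ and $p$, such that:
\begin{enumerate}
\item Every eigenform satisfies (\ref{eq:oc}) with $A=C$, and its coefficients generate an extension of $\bbF_p((T))$ of degree at most $C$.
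\item The set of eigenforms is compact, and it meets at most $Cj$ congruence classes modulo $T^j$.
\item There are countably many eigenforms of finite slope, and the eigenforms of infinite slope form a Cantor set.
\end{enumerate}
\end{maincorollary}

Thus all but countably many eigenforms have prime-to-$p$ eigenvalues that belong to no finite slope eigenform of weight $\kappa$ and tame level $N$.

\subsubsection{Galois representations}\label{sss:galois}
For the next statement only, suppose $p \geq 5$. Let $\bbF \subset \calO_L$ be a sufficiently large finite field and $\rhobar: G_\bbQ \rightarrow \GL_2(\bbF)$ an odd representation such that
\begin{enumerate}
\item[(a)] $\rhobar|_{G_{\bbQ(\zeta_p)}}$ is absolutely irreducible,
\item[(b)] $\rhobar|_{G_{\bbQ_p}}$ has only scalar endomorphisms, and its semisimplification is not a twist of $1 \oplus \omega$, where $\omega$ is the mod $p$ cyclotomic character, and
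\item[(c)] there is no prime $\ell \equiv -1 \bmod p$ such that $\rhobar$ is irreducible on the decomposition group at $\ell$ and reducible on the inertia group.
\end{enumerate}
Let $R_{\rhobar}$ be the universal ring for deformations that are minimally ramified away from $p$.

\begin{maincorollary}\label{main:galois}
Let $\rho: G_\bbQ \rightarrow \GL_2(\calO_L)$ be given by a continuous homomorphism $R_{\rhobar} \rightarrow \calO_L$. Suppose that, up to a character of finite order, $\det \rho$ is the composite of $\kappa$ with the pro-$p$ part of the cyclotomic character. The following are equivalent:
\begin{enumerate}
\item There is an eigenform $f$, of some tame level, with $a_\ell(f)=\mathrm{tr}\,\rho(\mathrm{Frob}_\ell)$ for almost all $\ell$.
\item There is an $\epsilon>0$ such that, for every sufficiently large $n$, the representation $\theta_n(\rho|_{G_{\bbQ_p}}) \bmod p^\epsilon$ lifts to a potentially Barsotti--Tate representation of inertial type $1 \oplus \psi_n$, where $\psi_n$ has conductor $p^{n+1}$.
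\end{enumerate}
\end{maincorollary}

Here $\mathrm{Frob}_\ell$ is an arithmetic Frobenius, and the lifts in (2) are over finite extensions of $\bbQ_p$ in $\bfC$. Condition (2) involves only the restriction of $\rho$ to $G_{\bbQ_p}$; it replaces the condition on Hodge--Tate--Sen weights.

\subsection{Outline of the proof}
The main point is to show that an arbitrary eigenform is a limit of finite slope ones. As in \cite{howe, pan}, we do this in the highest weight part of completed cohomology, or rather in its dual $\bfH=\varprojlim_n H^1(\Gamma_1(Np^n),\bbZ_p)$. The Hodge--Tate comparison used there involves powers of $p$, so we compare annihilators instead, using the Igusa components in the reduction of $J_1(Np^n)$ in the manner of Mazur--Wiles \cite{mw}. There are then three steps.

First, we cut a completion of $\bfH$ into Hecke-stable blocks of bounded dimension, and show that the $k$-th block is concentrated, with exponential decay, around degree $p^2k$ in a basis of monomials. The input is that the Newton polygon of $U_p$ touches its Hodge polygon. This argument is due to Liu--Wan--Xiao \cite{lwx}, and Diao--Yao \cite{dy} adapted it to modular curves using partial modular symbols. We need a sharp Hodge bound on $\bfH$ itself, so we give a complete proof.

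Second, the matrices of the prime-to-$p$ Hecke operators are almost periodic along the diagonal. A concentrated eigenvector can therefore be translated, and it follows that the eigensystems in the $k$-th block vary $p$-adically continuously with $k$ (Proposition \ref{prop:shift}).

Third, because of this continuity, a Hecke operator of degree about $d$ that vanishes on the first $d$ eigensystems is divisible by $T^{\epsilon d \log d}$ at \emph{all} finite slope eigensystems. At an eigensystem outside their closure its valuation can be made $O(d)$. The factor $\log d$ contradicts the comparison of annihilators.

\subsection{Organization} The comparison of annihilators is in \S\ref{sec:igusa}, and the blocks are constructed in \S\ref{sec:cohomology}. In \S\ref{sec:moving} we move eigenvectors between blocks and between weights, and prove Theorem \ref{main:tilt} and Corollary \ref{main:structure}. Corollary \ref{main:galois} is proved in \S\ref{sec:galois}, which is the only place where we use the $p$-adic Langlands correspondence.

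\section{Constructions on Igusa curves}\label{sec:igusa}

\subsection{Conventions}
Unless we say otherwise, $\epsilon$ denotes a positive constant that may decrease from line to line, and both $\epsilon$ and the constants implied by $O(\cdot)$ depend only on $N$ and $p$.

Let $\Lambda=\bbZ_p[[1+p\bbZ_p]]=\bbZ_p[[T]]$, with $T=[1+p]-1$. It maps to $\calO_L$ via $\kappa$. Let $\bbT$ be the polynomial ring over $\Lambda$ in symbols $U$ and $T_m$, for $m>1$ prime to $p$, and put $T_1=1$ and $T_{mp^j}=T_mU^j$. The ring $\bbT$ acts on modular forms and on cohomology of level $\Gamma_1(Np^n)$, $n \geq 1$, with $U$ acting as $U_p$ and $\Lambda$ by diamond operators.

An \emph{eigensystem} is a homomorphism of $\Lambda$-algebras out of $\bbT$. For eigensystems $\lambda$ and $\lambda'$ with values in $\calO_L$ we put
\[ f_\lambda=\sum_{m \geq 1}\lambda(T_m)q^m, \qquad v(\lambda,\lambda')=\inf_{t \in \bbT} v(\lambda(t)-\lambda'(t)). \]
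The infimum can be taken over the generators, so it defines the topology of \S\ref{ss:results} on the series $f_\lambda$. Every eigenform is $f_\lambda$ for a unique $\lambda$.

\subsection{Poles and level}\label{ss:poles}
Let $\Ig_n$ be the smooth proper Igusa curve of level $p^n$ over $X_1(N)_{\bbF_p}$. We recall the following from \cite[Chapter 12, especially \S12.9]{km}. The curve $\Ig_n$ is geometrically connected. It is a Galois cover with group $(\bbZ/p^n)^\times$, totally ramified at the supersingular points and \'etale elsewhere. It carries a differential $\eta$ with $q$-expansion $dq/q$, which has simple poles at the cusps, a zero of order $p^{2n-1}$ at each supersingular point, and no other zeros or poles.

Let $V_n$ be the ring of functions on the complement of the supersingular points, and $V_n^0$ the ideal of the cusps. Then $V=\bigcup V_n$, and for $g \in V_n$ we have $\deg g=\max_x(-\ord_x g)/e_n$, where $x$ runs over the supersingular points. A function of negative degree is zero.

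The affine curve $\mathrm{Spec}\, V_n$ is the special fiber of the smooth model of $X_1(Np^n)$ over $\bbZ_p$ that classifies embeddings of $\mu_{Np^n}$. Let $\overline{S}_n \subset \bbF_p[[q]]$ be the reduction of the lattice of weight two cusp forms of level $\Gamma_1(Np^n)$ with coefficients in $\bbZ_p$. Restricting $g\, dq/q$ to the special fiber and dividing by $\eta$ shows that $\overline{S}_n \subset V_n^0$. Under this inclusion, the diamond operators in $1+p\bbZ_p$ act by the covering group.

\begin{lemma}\label{lemma:igusa}\hfill
\begin{enumerate}
\item If $g \in V_n^0$ and $\deg g \leq p^{n-1}$, then $g \in \overline{S}_n$, and $g$ is killed by every $t \in \bbT$ that kills $H^1(\Gamma_1(Np^n),\bbF_p)$.
\item Every element of $\overline{S}_n$ has degree $O(p^n)$.
\end{enumerate}
\end{lemma}

In particular $V^0=\bigcup \overline{S}_n$, and this gives the action of $\bbT$ on $V^0$.

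\begin{proof}
For (1), note that $g\eta$ is a holomorphic differential on $\Ig_n$, because $p^{n-1}e_n \leq p^{2n-1}$. Over the integers $\calO$ of a finite extension of $\bbQ_p$, choose a semistable model $\mathcal{X}$ of $X_1(Np^n)$ that has $\Ig_n$ as a component of its special fiber. Let $J$ be the Jacobian. The lattice $M=H^0(\mathcal{X},\omega_{\mathcal{X}/\calO})$ is the cotangent space of the N\'eron model of $J$, so it is stable under $\End(J)$. Extended by zero, $g\eta$ is a section of the dualizing sheaf of the special fiber, and so it lifts to an element of $M$. This lift is a cusp form with $q$-expansion in $\calO[[q]]$ reducing to $g$. Hence $g \in \overline{S}_n$. If $t$ kills $H^1(\Gamma_1(Np^n),\bbF_p)$ then it kills $J[p]$, so it is divisible by $p$ in $\End(J)\otimes \bbZ_p$. Thus $tM \subset pM$ and $tg=0$.

For (2), fix a non-zero $g_1 \in \overline{S}_1$. Choose $g \in \overline{S}_n \otimes \overline{\bbF}_p$ that has, at every supersingular point, the smallest order attained on this space. Lift $g\eta$ to a holomorphic differential on $X_1(Np^n)$. By Weierstrass preparation on the smooth model, the zeros of $g\eta$ away from the supersingular points lift to zeros in characteristic zero, so there are $O(p^{2n})$ of them. A canonical divisor has degree at least $-2$, so the sum of the orders of $g\eta$ at the supersingular points is at least $-O(p^{2n})$. The number of these points is fixed, and at each of them $\ord_x(g\eta) \leq \ord_x(g_1\eta)=O(p^{2n})$. Hence $\ord_x g \geq -O(p^{2n})$ for every $x$, and we divide by $e_n$.
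\end{proof}

\subsection{Annihilators}
Let $I_n \subset \bbT$ be the annihilator of $H^1(\Gamma_1(Np^{n+1}),\bbF_p)$.

\begin{definition}
Let $\bbT' \subset \bbT$ be a $\Lambda$-subalgebra. A homomorphism of $\Lambda$-algebras $\lambda: \bbT' \rightarrow \calO_L$ is \emph{moderate} if there is an $a>0$, which may depend on $\lambda$, such that
\[ v(\lambda(t)) \geq ap^n \quad \textrm{for all large $n$ and all } t \in I_n \cap \bbT'. \]
\end{definition}

\begin{lemma}\label{lemma:moderate}\hfill
\begin{enumerate}
\item If $f_\lambda$ is an eigenform, then $\lambda$ is moderate.
\item If $f \in \calO_L[[q]]$ satisfies condition (3) of Theorem \ref{main:tilt} for $n \geq n_0$, then $f$ is an eigenform, and it satisfies (\ref{eq:oc}) with $A$ depending only on $N$, $p$, $\epsilon$ and $n_0$. Here we allow $v(a_p)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take $j=\lfloor p^n/A \rfloor$. Since $\kappa(1+p)^{p^n}=1+T^{p^n}$, the reduction $f_\lambda \bmod T^j$ is fixed by $1+p^{n+1}\bbZ_p$. It is therefore a combination of elements of $V^0_{n+1}$ of degree at most $p^n$. By Lemma \ref{lemma:igusa}-(1) it is killed by $I_n$, and looking at the coefficient of $q$ gives $v(\lambda(t)) \geq j$ for $t \in I_n$.

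For (2), we may assume $\epsilon \leq 1$. Given $j$, take the least $n \geq n_0$ with $\epsilon e_n \geq j$. Then $f \bmod T^j$ lies in $\overline{S}_{n+1}\otimes \calO_L/T^j$ and is a normalized eigenvector of weight $\kappa$, because $\theta_n$ identifies it with a reduction of $f_n$. As $p^n/j$ is bounded, Lemma \ref{lemma:igusa}-(2) gives (\ref{eq:oc}).
\end{proof}

\section{Constructions on cohomology}\label{sec:cohomology}

\subsection{Measures}
Let $\calW=\bbZ_p \times (1+p\bbZ_p)$, viewed as a set of column vectors. It is preserved by the monoid of matrices $\mat{a}{b}{c}{d} \in M_2(\bbZ_p)$ with $c \equiv 0$ and $d \equiv 1 \bmod p$. Let $\calI$ be the group of units of this monoid, and put
\[ \bfn(b)=\begin{bmatrix} 1 & b \\ 0 & 1\end{bmatrix}, \quad \beta=\begin{bmatrix} p & 0 \\ 0 & 1\end{bmatrix}, \quad K=1+pM_2(\bbZ_p), \quad K'=\beta^{-1}K\beta. \]
Both $K$ and $K'$ are uniform pro-$p$ groups, and both are normal in $\calI$.

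Let $\bfD$ be the module of $\bbZ_p$-valued measures on $\calW$. We identify it with $\Lambda[[X]]$ by sending the Dirac measure at $(zy,y)$ to $[y](1+X)^z$. Then $\bfn(b)$ acts as multiplication by $(1+X)^b$, and $\beta$ acts by the substitution $X \mapsto (1+X)^p-1$. We extend the action by continuity to $R[[X]]$, where $R$ is the local domain
\[ R=\Lambda[[Y]]/(YT^2-p). \]
The following estimates are a form of those in \cite[\S3]{lwx}; the use of a uniform group to prove them follows Johansson--Newton \cite{jn}.

\begin{lemma}\label{lemma:filtrations}
Let $\fra=(T,X)$ and $\frb=(T,X^p)$, as ideals of $R[[X]]$, and let $m \geq 0$.
\begin{enumerate}
\item $\calI$ preserves $\fra^m$ and $\frb^m$, and $\calI\beta\calI$ maps $\fra^m$ into $\frb^m$.
\item $(g-1)\fra^m \subset \fra^{m+1}$ for $g \in K'$, and $(g-1)\frb^m \subset \frb^{m+1}$ for $g \in K$.
\item If $\gamma \in \calI$ has determinant one and lower left entry $pc'$, then
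\[ \gamma X^m \equiv (X+c'T)^m \bmod \fra^{m+1}. \]
\end{enumerate}
\end{lemma}
\begin{proof}
The group $K'$ has the ordered basis
\[ g_1=\bfn(1), \quad g_2=\diag(1+p,1+p), \quad g_3=\diag(1+p,1), \quad g_4=\mat{1}{0}{p^2}{1}. \]
If $\frm$ is the maximal ideal of $\bbZ_p[[K']]$, then $\frm^m$ consists of the series
\[ \sum_{i \in \bbZ_{\geq 0}^4} b_i (g_1-1)^{i_1}\cdots(g_4-1)^{i_4} \quad \textrm{with } v_p(b_i)+i_1+\dots+i_4 \geq m \]
(see \cite[Chapter 7]{ddms}). Now $g_1-1$ and $g_2-1$ act as $X$ and $T$, while $g_3$ and $g_4$ fix $1 \in \bfD$. So $\bfD$ is generated by $1$, and $\frm^m\bfD=(p,T,X)^m$. As $\calI$ normalizes $K'$ and $p \in TR$, the claims that involve only $\fra$ follow.

Next, $R[[X]]$ is free over $\beta R[[X]]$ with basis $(1+X)^b$, $0 \leq b<p$, and $\frb=(T,\beta X)$. Thus
\[ \frb^m=\bigoplus_{b=0}^{p-1}\bfn(b)\beta\fra^m. \]
For $g \in \calI$ we can write $g\bfn(b)\beta=\bfn(b')\beta g'$ with $g' \in \calI$. If $g \in K$, we can take $b'=b$ and $g' \in K'$. This proves the rest of (1) and (2).

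For (3), let $g \in K'$. The commutator of $g$ and $\bfn(1)$ is $w^p$ for some $w \in K'$. The element $w^p-1 \in (w-1)^p+p(w-1)\bbZ[w]$ maps $\fra^m$ into $\fra^{m+3}$, because $p \geq 3$ and $p \in T^2R$. Hence the degree one operator induced by $g-1$ on $\bigoplus \fra^m/\fra^{m+1}$ commutes with $X$, and so it is multiplication by the class of $(g-1)\cdot 1$. If $\gamma=\mat{a}{b}{c}{d}$, we apply this to
\[ g=\gamma\bfn(1)\gamma^{-1}=\begin{bmatrix} 1-ac & a^2 \\ -c^2 & 1+ac \end{bmatrix}. \]
Since $a \equiv 1 \bmod p$, we have $(g-1)\cdot 1 \equiv X+c'T \bmod \fra^2$. Finally, $\gamma X^m=(g-1)^m\gamma\cdot 1$ and $\gamma \cdot 1 \equiv 1 \bmod \fra$.
\end{proof}

\subsection{Coordinates}
\subsubsection{The cohomology group}\label{sss:shapiro}
Let $\Gamma=\Gamma_1(Np)$ and $\bfH=H^1(\Gamma,\bfD)$. For $m$ prime to $p$, we let $T_m$ act by the union of double cosets formed by the integer matrices of determinant $m$ with $c \equiv 0$ and $d \equiv 1 \bmod Np$. We let $U$ act by $\Gamma\beta\Gamma=\bigsqcup_{b=0}^{p-1} \bfn(b)\beta\Gamma$.

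Let $\calW_n$ be the quotient of $\calW$ that remembers $z \bmod p^n$ and $y \bmod p^{n+1}$. The group $\Gamma$ acts transitively on $\calW_n$, and the stabilizer of $(0,1)$ is $\beta^n\Gamma_1(Np^{n+1})\beta^{-n}$. Shapiro's lemma gives
\[ H^1(\Gamma,\bbZ_p[\calW_n])=H^1(\Gamma_1(Np^{n+1}),\bbZ_p), \]
and this respects the action of $\bbT$. For $T_m$, one sees this by choosing coset representatives that fix $(0,1) \in \calW_n$. For $U$, only the coset with $b=0$ contributes to the component at $(0,1)$. It does so through the $p$ matrices $\beta\bfn(jp^{n-1})$, which become $\bfn(j)\beta$ after conjugation by $\beta^n$. Passing to the limit over $n$, we see that our operators commute and make $\bfH$ a $\bbT$-module. Since $\Gamma$ is free, we also get a $\bbT$-linear surjection
\begin{equation}\label{eq:surjection} \bfH \twoheadrightarrow H^1\big(\Gamma,\bbF_p[[T,X]]/(T^{p^n},X^{p^n})\big)=H^1(\Gamma_1(Np^{n+1}),\bbF_p). \end{equation}

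\subsubsection{Normalized cocycles}
The curve $Y_1(Np)$ has more than one cusp, so $\gamma_0=\bfn(1)$ is part of a free basis $\gamma_0,\dots,\gamma_h$ of $\Gamma$. The map $\mat{a}{b}{c}{d} \mapsto (b,c/p)$ is a surjective homomorphism $\Gamma \rightarrow \bbF_p^2$. After multiplying basis elements by powers of one another and reordering, we may therefore assume that
\[ \gamma_0=\bfn(1), \qquad \gamma_1 \in K \smallsetminus K', \qquad \gamma_2,\dots,\gamma_h \in K \cap K'. \]

A cocycle is determined by its values $x=(x_0,\dots,x_h)$ on the basis, and the coboundary of $\mu$ is $\partial\mu=(X\mu,(\gamma_1-1)\mu,\dots,(\gamma_h-1)\mu)$. Put $B\mu=(\mu-\mu(0))/X$. The map $\Pi x=x-\partial Bx_0$ identifies
\[ H^1(\Gamma,R[[X]])=R \oplus R[[X]]^h, \]
and similarly for $\bfH$. A topological basis is given by the constant $1$ in slot $0$ and the monomials $X^j$ in slots $1,\dots,h$; we call $j$ the \emph{degree}. For an operator $t$, we write $t_{j,j'}$ for any matrix entry with input of degree $j'$ and output of degree $j$, and suppress the slots.

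Each $t \in \bbT$ acts as $\Pi\tilde{t}$ for a square matrix $\tilde{t}$ acting on cocycles. The entries of $\tilde{t}$ lie in $\bbZ[\calI]$ for $t=T_m$ with $p \nmid m$, and in $\bbZ[\calI\beta\calI]$ for $t=U$. In all cases $\tilde t$ preserves the $\fra$-adic filtration, and $\Pi$ lowers it by at most one. Hence
\begin{equation}\label{eq:entries} t_{j,j'} \in T^{\max(j'-j-1,0)}R \quad \textrm{for all } t \in \bbT. \end{equation}

\subsubsection{Weights}
We will use the following specializations of $R$ to a discretely valued field $E$, and call them \emph{weights}:
\begin{enumerate}
\item the boundary weight, with $E=\bbF_p((T))$ and $Y \mapsto 0$;
\item for $l \geq 0$ and $n \geq 2$, the weight $(l,n)$, with $E=\bbQ_p(\zeta_{p^n})$ and $1+T \mapsto (1+p)^l\zeta_{p^n}$.
\end{enumerate}
In each case $R \rightarrow \calO_E$ is local and $T$ is a uniformizer. We always normalize $v(T)=1$, so that $v(p)=e_n$ at the weight $(l,n)$. \emph{All constants below are independent of the weight.}

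For $0<\alpha \leq 1$, let $H_\alpha$ be the $E$-Banach space with the monomials as orthogonal basis and valuation $v_\alpha(X^j)=\alpha j$. The spaces $H_\alpha$ increase with $\alpha$. By (\ref{eq:entries}), $\bbT$ acts on each of them, with $v_\alpha(tx) \geq v_\alpha(x)-1$.

\subsection{The Hodge bound}
The monomial basis does not give a sharp bound for $U$, so we modify it in slot $1$. Let $pc'$ be the lower left entry of $\gamma_1$, so that $c' \in \bbZ_p^\times$. For each $m \geq 1$ prime to $p$, replace $X^{m-1}$ in slot $1$ by
\[ y_m=\frac{(X+c'T)^m-X^m}{T}=mc'X^{m-1}+\cdots. \]
This change of basis is triangular with units on the diagonal, and it is homogeneous in $T$ and $X$. For an element $e$ of the new basis, put
\[ w_0(e)=\lfloor \deg e/p \rfloor, \qquad w_1(e)=\begin{cases} \deg e+1 & \textrm{if $e$ is one of the $y_m$,} \\ \deg e & \textrm{otherwise.} \end{cases} \]
Let $\nu_1 \leq \nu_2 \leq \cdots$ be the list of the numbers $w_1(e)-w_0(e)$. It consists of $h$ copies of the sequence $m-\lfloor m/p \rfloor$, $m \geq 0$: there is one from each of the slots $2,\dots,h$, and one from slots $0$ and $1$ together. In particular, no value occurs more than $2h$ times, and
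\begin{equation}\label{eq:hodge-sum} \nu_d=\Big(1-\frac{1}{p}\Big)\frac{d}{h}+O(1), \qquad \sum_{d \leq hM}\nu_d=\frac{(p-1)hM^2}{2p} \quad \textrm{if } p \mid M. \end{equation}
The \emph{Hodge polygon} is the polygon with slopes $\nu_d$.

\begin{lemma}\label{lemma:hodge}
For $e$ and $e'$ in the new basis, the coefficient of $e'$ in $Ue$ lies in $T^{w_1(e)-w_0(e')}R$.
\end{lemma}
\begin{proof}
We have $B\frb^m \subset \frb^{m-1}$ and $\gamma_1,\dots,\gamma_h \in K$, so $\Pi$ preserves $(\frb^m)^{h+1}$ by Lemma \ref{lemma:filtrations}-(2). Hence $\Pi\tilde{U}$ maps $(\fra^m)^{h+1}$ into $(\frb^m)^{h+1}$. If $e$ is a monomial, this shows that the coefficient of $X^j$ in $Ue$ lies in $T^{w_1(e)-\lfloor j/p \rfloor}R$.

If $e=y_m$, then parts (2) and (3) of Lemma \ref{lemma:filtrations} show that $Te-\partial X^m$ lies in $(\fra^{m+1})^{h+1}$. So $TUe \in (\frb^{m+1})^{h+1}$, and we reach the same conclusion. Finally, $X^j$ is a $\bbZ_p$-combination of the elements $T^{j-\deg e'}e'$ with $\deg e' \leq j$, and $j-\deg e' \geq \lfloor j/p \rfloor-w_0(e')$.
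\end{proof}

It follows that the $d$-th coefficient $c_d \in R$ of the Fredholm determinant of $U$ is divisible by $T^{\nu_1+\dots+\nu_d}$. At each weight, we extend $w_0$ and $w_1$ to valuations on $H_{1/p}$ and $H_1$ for which the new basis is orthogonal. This basis is also orthogonal for every $v_\alpha$, so
\begin{equation}\label{eq:two-norms} |w_0-v_{1/p}| \leq 1, \qquad |w_1-v_1| \leq 1, \qquad w_0(Ux) \geq w_1(x). \end{equation}
Thus $U$ is compact on $H_\alpha$ for $1/p \leq \alpha \leq 1$, its finite slope subspaces do not depend on $\alpha$, and its Newton polygon lies on or above the Hodge polygon. We use the Riesz theory of \cite{serre} for these operators.

\subsection{Classical weights}

\begin{lemma}\label{lemma:classical}\hfill
\begin{enumerate}
\item At the weight $(l,n)$, the Newton and Hodge polygons meet at $d=h(l+1)p^n$.
\item At the weight $(0,n)$, every eigensystem in $S_2(\chi_n)$ occurs in the finite slope part of $H_\alpha$. Conversely, an eigensystem $z$ that occurs there with $v(z(U))<e_n$ occurs in $M_2(\chi_n)$, and it is cuspidal if $v(z(U))>0$.
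\end{enumerate}
\end{lemma}
\begin{proof}
Integration against the functions of $z$ that are polynomial of degree at most $l$ on each class modulo $p^n$ gives an equivariant quotient
\[ W=E[X]/\big((1+X)^{p^n}-1\big)^{l+1} \]
of $\calO_E[[X]][1/p]$. The roots of $(1+X)^{p^n}-1$ have valuation at least one, so we get a continuous $\bbT$-linear surjection from $H_\alpha$ onto $H^{\cl}=H^1(\Gamma,W)$. As in \ref{sss:shapiro}, $H^{\cl}$ is the $\chi_n$-part of $H^1(\Gamma_1(Np^{n+1}),\mathrm{Sym}^lE^2)$. It has dimension $d$, since $W^\Gamma=0$. By the Eichler--Shimura isomorphism its eigensystems, with multiplicity, are those of $M_{l+2}(\chi_n) \oplus S_{l+2}(\chi_n)$.

The nebentypus is primitive at $p$. So the eigenvalues of $U_p$ on cusp forms have complex absolute value $p^{(l+1)/2}$ \cite[Theorem 4.6.17]{miyake}. For an Eisenstein series, exactly one of its two characters is ramified at $p$. The eigenvalue is then a root of unity or $p^{l+1}$ times a root of unity, and exchanging the two characters exchanges the two cases. Thus $\Delta=\det(U|H^{\cl}) \in \bbQ(\zeta_{p^n})$ satisfies $\Delta\overline{\Delta}=p^{(l+1)d}$. There is only one prime above $p$ in this field, so
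\[ v(\Delta)=e_n(l+1)d/2=\nu_1+\dots+\nu_d \]
by (\ref{eq:hodge-sum}). This proves (1). It also shows that $H^{\cl}$ accounts for the $d$ smallest slopes and that the remaining slopes are at least $\nu_{d+1}$. For $l=0$ we have $\nu_{d+1}=e_n$, and the Eisenstein slopes are $0$ and $e_n$. This gives (2).
\end{proof}

\begin{lemma}\label{lemma:vertices}
At every weight and for every $k \geq 1$, the Newton polygon has a vertex on the Hodge polygon at some $d_k$ with $hp^2k-4h \leq d_k \leq hp^2k$.
\end{lemma}
\begin{proof}
Suppose the polygons meet at a point $d$ that is not a vertex of the Newton polygon. By convexity, the whole Newton segment through $d$ lies on the Hodge polygon, so its length is at most $2h$. Thus, wherever the polygons meet, there is a Newton vertex on the Hodge polygon at most $2h$ to the left.

By Lemma \ref{lemma:classical}, at the weight $(k-1,2)$ there is such a vertex $d \in [hp^2k-2h,hp^2k]$. Then $c_d/T^{\nu_1+\dots+\nu_d}$ specializes to a unit, so it is a unit in the local ring $R$. Hence the polygons meet at $d$ at every weight, and we apply the first paragraph again.
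\end{proof}

\subsection{Blocks}
From now on $H=H_{1/2}$. We give $H$ the \emph{rescaled} basis $T^{-\lfloor j/2 \rfloor}X^j$, and write $v(x)$ for the least valuation of a coordinate of $x$ in this basis. We write $t^*_{j,j'}$ for matrix entries in this basis. By (\ref{eq:entries}), for every $t \in \bbT$ we have
\begin{equation}\label{eq:decay} t^*_{j,j'} \in T^{-1}R \quad \textrm{and} \quad v(t^*_{j,j'}) \geq \tfrac{1}{2}|j-j'|-O(1). \end{equation}
Put $r=h(p^2+4)$.

\begin{proposition}\label{prop:blocks}
At every weight there are idempotents $P_1,P_2,\dots$ on $H$ that commute with $\bbT$ and have the following properties.
\begin{enumerate}
\item The rank of $P_k$ is between $1$ and $r$, and $x=\sum_kP_kx$ for all $x \in H$.
\item The eigenvalues of $U$ on $P_kH$ have valuation $(p^2-p)k+O(1)$.
\item $v\big((P_k)^*_{j,j'}\big) \geq \frac{1}{6}\big(|j-p^2k|+|j'-p^2k|\big)-O(1)$.
\end{enumerate}
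\end{proposition}
\begin{proof}
Let $d=d_k$, and let $P=P_{\leq k}$ be the Riesz projector onto the subspace $M$ belonging to the $d$ smallest slopes. Put $\Delta=\det(U|M)$, so that $v(\Delta)=\nu_1+\dots+\nu_d$. We first prove a linear version of Katz's Hodge--Newton decomposition \cite{katz}:
\begin{equation}\label{eq:hodge-newton}
\begin{aligned} w_0(Px) &\geq w_0(x), & w_0(Px) &\geq w_1(x)-\nu_d, \\ w_1(Px) &\geq w_1(x), & \quad w_1((1-P)x) &\geq w_0(x)+\nu_{d+1}. \end{aligned}
\end{equation}

Let $w$ be $w_0$ or $w_1$, and scale the new basis to be orthonormal for $w$. By Lemma \ref{lemma:hodge}, the columns of $U$ (for $w_0$) or its rows (for $w_1$) are divisible by $T^{\nu_1},T^{\nu_2},\dots$. So $\Delta^{-1}\wedge^dU$ has norm at most one. Choose an orthonormal basis $x_1,\dots,x_d$ of $M$, let $w(x) \geq 0$, and write $Px=\sum b_ix_i$. Replace $x_i$ by $x$ in $x_1\wedge\dots\wedge x_d$ and apply the powers of $\Delta^{-1}\wedge^dU$. Because $d$ is a vertex, the result converges to $b_i\,x_1\wedge\dots\wedge x_d$. Hence $v(b_i) \geq 0$, which gives the two inequalities on the left.

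Let $\calL_0 \subset \calL_1$ be the unit balls for $w_0$ and $w_1$. We have just seen that $P$ splits both of them. It therefore splits the modules of finite length
\[ \calL_0/(\calL_0 \cap T^s\calL_1) \cong \bigoplus_i \calO_E/T^{\max(s-\nu_i,0)}. \]
Taking $s$ large, we see that the exponents of the elementary divisors of $P\calL_0 \subset P\calL_1$ are $d$ of the numbers $\nu_i$. Their sum is at most $v(\Delta)$, since $UP\calL_1 \subset P\calL_0$ by (\ref{eq:two-norms}). So they are $\nu_1,\dots,\nu_d$, and $T^{\nu_d}P\calL_1 \subset \calL_0$. Taking $s=\nu_{d+1}$ and comparing lengths gives $(1-P)\calL_0 \subset T^{\nu_{d+1}}\calL_1$. This proves (\ref{eq:hodge-newton}).

Put $P_{\leq 0}=0$, $d_0=0$, and $P_k=P_{\leq k}(1-P_{\leq k-1})$. This has rank $d_k-d_{k-1} \in [1,r]$. Its slopes lie between $\nu_{d_{k-1}+1}$ and $\nu_{d_k}$, and both of these equal $(1-1/p)p^2k+O(1)$. This is (2). Combining (\ref{eq:two-norms}) and (\ref{eq:hodge-newton}), we get
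\[ v_\alpha(P_kx)-\alpha p^2k \geq v_{\alpha'}(x)-\alpha'p^2k-O(1) \quad \textrm{for all } \alpha,\alpha' \in \{1/p,1\}. \]
In terms of rescaled entries, this says
\[ v\big((P_k)^*_{j,j'}\big) \geq (\tfrac12-\alpha)(j-p^2k)+(\alpha'-\tfrac12)(j'-p^2k)-O(1). \]
We choose $\alpha$ and $\alpha'$ according to the signs of $j-p^2k$ and $j'-p^2k$. Since $\frac12-\frac1p \geq \frac16$, we obtain (3).

By (3), the $P_{\leq k}$ are uniformly bounded on $H$. For $x \in H_{1/p}$, (\ref{eq:hodge-newton}) shows that $(1-P_{\leq k})x$ stays bounded in $H_{1/p}$ and tends to zero in $H_1$. As $v_\alpha$ is concave in $\alpha$, it tends to zero in $H$. Since $H_{1/p}$ is dense in $H$, (1) follows.
\end{proof}

\section{Moving eigenvectors}\label{sec:moving}

We extend scalars to $F=L$ at the boundary weight and to $F=\bfC$ at the weight $(0,n)$. We write $Z_k$, respectively $Z_k^{(n)}$, for the set of eigensystems occurring in $P_kH_F$, and we put $Z=\bigcup_kZ_k$. These eigensystems take values in $\calO_F$, because the operators in $\bbT$ are uniformly bounded.

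If $x \in P_kH_F$ and $v(x)=0$, then Proposition \ref{prop:blocks}-(3) shows that its coordinates satisfy
\begin{equation}\label{eq:localized} v(x_j) \geq \tfrac16|j-p^2k|-O(1). \end{equation}
In particular, $x$ has a unit coordinate in degree $p^2k+O(1)$.

\subsection{Approximate eigenvectors}

\begin{lemma}\label{lemma:approx}
Let $x \in H_F$ satisfy $v(x)=0$ and have a unit coordinate in degree $j$. Let $\mathcal{G}$ be a subset of $\bbT$, and suppose there are $\lambda_t \in \calO_F$ with $v(tx-\lambda_tx) \geq M$ for all $t \in \mathcal{G}$. Then, for some $k=j/p^2+O(1)$, there is an eigensystem $z$ occurring in $P_kH_F$ with
\[ v(z(t)-\lambda_t) \geq M/r-O(1) \quad \textrm{for all } t \in \mathcal{G}. \]
\end{lemma}
\begin{proof}
Since $x=\sum P_kx$, there is a $k$ for which $y=P_kx$ has a coordinate of valuation at most zero in degree $j$. Proposition \ref{prop:blocks}-(3) gives $j=p^2k+O(1)$ and $v(ty-\lambda_ty) \geq M-O(1)$ for $t \in \mathcal{G}$.

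Triangularize the action of $\bbT$ on $P_kH_F$, with diagonal characters $z_1,\dots,z_{r'}$, where $r' \leq r$. For any $t_1,\dots,t_{r'} \in \mathcal{G}$, the operator $\prod_i(t_i-z_i(t_i))$ kills $y$. Replace the $t_i$ by the $\lambda_{t_i}$ one at a time. By (\ref{eq:decay}), all $\calO_F$-combinations of elements of $\bbT$ are uniformly bounded, so we get
\[ \sum_i v(\lambda_{t_i}-z_i(t_i)) \geq M-O(1). \]
If the conclusion failed for every $z_i$, we could choose the $t_i$ so as to violate this inequality.
\end{proof}

\subsection{Changing the weight}

\begin{proposition}\label{prop:transfer}
There are $\epsilon>0$ and $n_0$ such that the following holds for $n \geq n_0$. For every $z \in Z_k$ there are $k'=k+O(1)$ and $z' \in Z^{(n)}_{k'}$ with $\theta_n \circ z \equiv z' \bmod p^\epsilon$. Conversely, for every $z' \in Z^{(n)}_{k'}$ there are such a $k$ and $z$.
\end{proposition}
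\begin{proof}
The map $\theta_n$ identifies $\calO_L/T^{e_n-2}$ with $\calO_\bfC/T^{e_n-2}$. The two specializations of $R$ to this ring agree, since both kill $p$ and $Y$. By (\ref{eq:decay}), the rescaled matrices of $T\cdot t$ at the two weights therefore agree in this ring, for every $t \in \bbT$. Take an eigenvector $x$ at one of the weights with $v(x)=0$. Reduce $x$ and its eigenvalues modulo $T^{e_n-2}$, and lift them to the other weight, choosing the lift of $x$ to have finite support. Lemma \ref{lemma:approx} then applies with $\mathcal{G}=\bbT$ and $M=e_n-3$, and (\ref{eq:localized}) locates the new block.
\end{proof}

\subsection{Changing the slope}
In this subsection we work at the boundary weight.

\begin{lemma}\label{lemma:periodic}
Let $s \geq 1$, let $D \geq 0$ be a multiple of $(p-1)p^s$, and let $t=T_m$ with $p \nmid m$. For $j,j' \geq p^s/2$ and any two slots in $\{1,\dots,h\}$,
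\[ v\big(t^*_{j+D,j'+D}-t^*_{j,j'}\big) \geq p^{s-1}/2-O(1). \]
\end{lemma}
\begin{proof}
By the ultrametric inequality we may assume that $D=(p-1)p^s$. Note that $D$ is even, so rescaling multiplies the two entries by the same factor.

We first consider a single $\delta \in \calI$ acting on $\bbF_p[[T,X]]$. Its lower left entry is divisible by $p$, so
\[ \delta\bfn(p^s)\delta^{-1}=\bfn(up^s)g \quad \textrm{with } 1 \leq u \leq p-1 \textrm{ and } g \in 1+p^{s+1}M_2(\bbZ_p). \]
Write $g=g_0^{p^s}$ with $g_0 \in K$. In characteristic $p$ we have $g-1=(g_0-1)^{p^s}$, and this raises the $\frb$-adic filtration by $p^s$. Also $\bfn(p^s)-1=X^{p^s}$, and this raises it by $p^{s-1}$. Hence the operator $\delta X^{p^s}\delta^{-1}-uX^{p^s}$ raises the filtration by $2p^{s-1}$. Taking $(p-1)$-st powers, we see that $\delta X^D-X^D\delta$ raises it by $p^s$. Therefore
\[ (\delta X^D-X^D\delta)X^{j'} \in \fra^{j'+D} \cap \frb^{\lfloor j'/p \rfloor+p^s}. \]
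The coefficient of $X^{j+D}$ in this series is $\delta_{j+D,j'+D}-\delta_{j,j'}$. Its valuation is thus at least $j'-j$, and also at least $(j'-j)/p+p^{s-1}-1$. We average these bounds, giving the second one the weight $p/(2p-2) \in [\frac12,1]$. Together with Lemma \ref{lemma:filtrations}-(1), this gives, for all $j,j' \geq 0$,
\[ v\big(\delta^*_{j+D,j'+D}-\delta^*_{j,j'}\big) \geq p^{s-1}/2-O(1), \qquad v(\delta^*_{j,j'}) \geq \tfrac12|j-j'|-O(1). \]

Since $(B\delta)_{j,j'}=\delta_{j+1,j'}$, the same two estimates hold for $B\delta$. Now, each block of $t=\Pi\tilde{t}$ is a $\bbZ$-combination of operators $\delta$ and $\delta B\delta'$ with $\delta,\delta' \in \calI$. In the sum
\[ (\delta B\delta')^*_{j+D,j'+D}=\sum_{i \geq -D}\delta^*_{j+D,i+D}\,(B\delta')^*_{i+D,j'+D}, \]
the terms with $i<0$ have valuation at least $(j+j')/2-O(1)$. The terms with $i \geq 0$ agree with those of $(\delta B\delta')^*_{j,j'}$ to the required precision.
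\end{proof}

\begin{proposition}\label{prop:shift}
Let $s \geq 0$, and let $k,k' \geq p^s$ be congruent modulo $(p-1)p^s$. For every $z \in Z_k$ there are $k''=k'+O(1)$ and $z' \in Z_{k''}$ with
\[ v(z,z') \geq \epsilon p^s-O(1). \]
\end{proposition}
\begin{proof}
We may assume that $s$ is large. Let $x \in P_kH_L$ be an eigenvector for $z$ with $v(x)=0$, and put $J=p^{s+2}/2$. Discard the coordinates of $x$ with $|j-p^2k|>J$, and translate the others by $p^2(k'-k)$. This gives a vector $x'$ with $v(x')=0$ and with a unit coordinate in degree $p^2k'+O(1)$. The retained coordinates have degree at least $J$, both before and after translation.

Let $t=T_m$ with $p \nmid m$. By (\ref{eq:localized}), the discarded coordinates have valuation at least $J/6-O(1)$. So, by Lemma \ref{lemma:periodic}, the coordinates of $(t-z(t))x'$ with $|j-p^2k'| \leq J$ have valuation at least $\epsilon p^s-O(1)$. By (\ref{eq:decay}) and (\ref{eq:localized}), its other coordinates have valuation at least $J/6-O(1)$. Lemma \ref{lemma:approx} now gives a $z'$ that satisfies the required congruence on all these $T_m$. It holds on $U$ as well, because $z(U)$ and $z'(U)$ both have valuation at least $p^s-O(1)$ by Proposition \ref{prop:blocks}-(2).
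\end{proof}

Choosing $k' \in [p^s,p^{s+1}]$ when $k>p^{s+1}$, we see that for every $z \in Z$ and every $s$,
\begin{equation}\label{eq:net} v(z,z') \geq \epsilon p^s-O(1) \quad \textrm{for some } z' \in Z_{k''} \textrm{ with } k'' \leq p^{s+1}+O(1). \end{equation}

\subsection{Moderate eigensystems}

\begin{theorem}\label{thm:closure}
Let $\bbT' \subset \bbT$ be a $\Lambda$-subalgebra and let $\lambda: \bbT' \rightarrow \calO_L$ be moderate. Then $\lambda$ is a uniform limit of restrictions of elements of $Z$.
\end{theorem}
\begin{proof}
Suppose not. Then there is a $b>0$ such that, for each $z \in Z$, some $t_z \in \bbT'$ satisfies $v(\lambda(t_z)-z(t_z)) \leq b$. For a large integer $S$, put
\[ Q=\prod_{k \leq p^S}\ \prod_{z \in Z_k}\big(t_z-z(t_z)\big) \in \bbT' \otimes_\Lambda \calO_{L'}, \]
where $L' \subset L$ is a finite extension of $\bbF_p((T))$ containing the values of these $z$. Then
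\begin{equation}\label{eq:upper} v(\lambda(Q)) \leq brp^S. \end{equation}

We claim that $v(z(Q)) \geq \epsilon Sp^S$ for every $z \in Z$. Let $z \in Z_k$. If $k \leq p^S$, then $z(Q)=0$. Otherwise, let $s_0$ be a large constant and let $s_0 \leq s \leq S-s_0$. At least $p^{S-s-1}$ integers $k' \in [p^s,p^S-p^s]$ are congruent to $k$ modulo $(p-1)p^s$. Proposition \ref{prop:shift} attaches to them distinct indices $k'' \leq p^S$. Thus at least $p^{S-s-1}$ of the factors of $z(Q)$ have valuation at least $\epsilon p^s$. All the factors are integral, so
\[ v(z(Q)) \geq \sum_{s_0<s \leq S-s_0}p^{S-s-1}\cdot\epsilon\,(p^s-p^{s-1}). \]
Each term is a fixed positive multiple of $p^S$, which proves the claim.

Put $M=\epsilon Sp^S$. On each block, the Cayley--Hamilton theorem expresses $Q^r$ as a combination of lower powers of $Q$ with coefficients of valuation at least $M$. The powers of $Q$ and the idempotents $P_k$ are uniformly bounded, and $\sum P_k=1$. Hence
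\[ v(Q^rx) \geq v(x)+M-O(1) \quad \textrm{for all } x \in H_L. \]
Write $Q^r=\sum_i t_i \otimes \omega_i$, where $t_i \in \bbT'$ and the $\omega_i$ form a basis of $\calO_{L'}$ over $\bbF_p[[T]]$. The matrices of the $t_i$ have entries in $\bbF_p((T))$, so each $t_i$ satisfies the same bound. Undoing the rescaling, we get
\[ v\big((t_i)_{j,j'}\big) \geq M-j/2-O(1). \]
Choose $n$ with $M/2p<p^n \leq M/2$. If $S$ is large, the entries with $j<p^n$ are divisible by $T^{p^n}$. So $t_i \in I_n$ by (\ref{eq:surjection}). As $\lambda$ is moderate,
\[ r\,v(\lambda(Q)) \geq ap^n>a\epsilon Sp^S/2p. \]
For large $S$ this contradicts (\ref{eq:upper}).
\end{proof}

\subsection{Proof of Theorem \ref{main:tilt}}
Let $\overline{Z}$ be the closure of $Z$ in the set of eigensystems with values in $\calO_L$.

We first show that if $\lambda \in \overline{Z}$ and $v(\lambda(U))>0$, then $f_\lambda$ satisfies (3) with constants depending only on $N$ and $p$. Let $n$ be large. By (\ref{eq:net}) with $s=n-4$, there is a $z \in Z_k$ with $k \leq p^{n-3}+O(1)$ and $v(\lambda,z) \geq \epsilon p^n$. Proposition \ref{prop:transfer} gives an eigensystem $z'$ of weight $(0,n)$ with $\theta_n \circ \lambda \equiv z' \bmod p^\epsilon$. This congruence implies $v(z'(U))>0$, and Proposition \ref{prop:blocks}-(2) gives
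\[ v(z'(U)) \leq (p^2-p)p^{n-3}+O(1)<e_n. \]
By Lemma \ref{lemma:classical}, $z'$ is the eigensystem of a form $f_n \in S_2(\chi_n)$, as required.

By Lemma \ref{lemma:moderate}-(2), condition (3) implies (1). By Lemma \ref{lemma:moderate}-(1) and Theorem \ref{thm:closure}, the eigensystem of any eigenform lies in $\overline{Z}$. Thus (1) and (3) are both equivalent to the condition that $f=f_\lambda$ for some $\lambda \in \overline{Z}$. This condition is closed, so (2) implies (1). Conversely, if $\lambda$ is a limit of elements $z \in Z$, then eventually $v(z(U))>0$. The $f_z$ are then eigenforms, and they have finite slope. So (1) implies (2).

For the last assertion, the eigensystem of a non-ordinary form in $S_2(\chi_n)$ lies in some $Z^{(n)}_{k'}$ by Lemma \ref{lemma:classical}. By Proposition \ref{prop:transfer} it is congruent to $\theta_n \circ z$ for some $z \in Z$. Then $v(z(U))>0$, and we take $f=f_z$. \qed

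\subsection{Proof of Corollary \ref{main:structure}}
By Proposition \ref{prop:blocks}-(2), only finitely many elements of $Z$ have slope below any given bound. So the finite slope elements of $\overline{Z}$ lie in $Z$. In particular they are countable, and finitely many are ordinary.

The uniform value of $A$ now follows from Theorem \ref{main:tilt} and Lemma \ref{lemma:moderate}-(2). The values of any $z \in Z$ generate an extension of $\bbF_p((T))$ of degree at most $r$. So, given $t_0,\dots,t_r \in \bbT$, there is a relation $\sum b_iz(t_i)=0$ with $(b_i)$ a primitive vector in $\bbF_p[[T]]^{r+1}$. The set of primitive vectors is compact, so the same is true for every $\lambda \in \overline{Z}$. This proves (1).

By (\ref{eq:net}), $\overline{Z}$ meets $O(j)$ classes modulo $T^j$. It is complete, so it is compact. The set of eigenforms is obtained from it by removing at most finitely many isolated points, and this proves (2).

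For (3), note that $g \mapsto g(q^p)=g^p$ multiplies degrees on $V^0$ by $p$, and commutes with the diamond operators and the prime-to-$p$ Hecke operators. So for any eigenform $f$, the depletion $f^{[p]}=f-a_pf(q^p)$ is an eigenform of infinite slope. The eigenforms of infinite slope therefore form a non-empty compact ultrametric space, and we must show that it has no isolated point. Any point $f$ is a limit of distinct finite slope eigenforms $f_i$, and hence of their depletions. It is thus enough to show that only finitely many eigenforms have depletion $f$.

Suppose that $f_0,\dots,f_l$ do, with distinct $U_p$-eigenvalues $\alpha_i$, so that $f_i=\sum_{j \geq 0}\alpha_i^jf(q^{p^j})$. Choose $b_i \in \calO_L$ such that $\sum_i b_i\alpha_i^j$ vanishes for $j<l$ but not for $j=l$. Then $G=\sum b_i\alpha_i^lf_i$ is a non-zero form of weight $\kappa$, and $G(q^{p^l})=\sum b_if_i$. By (1), $G \bmod T^{p^n}$ is a combination of elements of $V_{n+1}$ of degree at most $Cp^{n-l}$.

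The diamond operator $\sigma$ of $(1+p)^{p^{n-1}}$ generates the Galois group of $\Ig_{n+1}$ over $\Ig_n$. Comparing the orders of $\eta$ on the two curves, we find that the different has exponent $(p-1)p^{2n}$ at each supersingular point. The ramification break is therefore $p^{2n}-1$, and $\sigma-1$ lowers degrees by at least $(p^{2n}-1)/e_{n+1} \geq p^{n-1}$. If $p^{l-1}>C$, we conclude that
\[ T^{p^{n-1}}G=(\sigma-1)G \equiv 0 \bmod T^{p^n} \]
for all $n$. Then $G=0$, a contradiction. Hence $l$ is bounded. \qed

\section{Galois representations}\label{sec:galois}

We keep the hypotheses of \ref{sss:galois}. Theorem \ref{thm:closure} reduces Corollary \ref{main:galois} to producing eigenvectors modulo $p^\epsilon$ in cohomology of finite level, and these come from local-global compatibility.

\subsection{Local-global compatibility}
Let $\calO$ be the ring of integers of a finite extension of $\bbQ_p$ with residue field $\bbF$, over which we take all deformation rings. Let $N_0$ be the prime-to-$p$ conductor of $\rhobar$, and $R_p$ the universal deformation ring of $\rhobar|_{G_{\bbQ_p}}$. Let $\tilde{H}_1$ be the completed $\calO$-homology of the modular curves of tame level $\Gamma_1(N_0)$, localized at the maximal ideal attached to $\rhobar$. We use the following result of Caraiani, Emerton, Gee, Geraghty, Pa\v{s}k\=unas and Shin \cite[\S\S6--7]{ceggps}, which is a form of Emerton's local-global compatibility theorem. (Their Galois representations are dual to ours.)

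\begin{theorem}\label{thm:lgc}
There is a profinite $R_p[\GL_2(\bbQ_p)]$-module $\tilde{P}$ with the following properties.
\begin{enumerate}
\item $\tilde{H}_1 \cong (\tilde{P}\,\widehat{\otimes}_{R_p}R_{\rhobar})^{\oplus 2}$, equivariantly for $\GL_2(\bbQ_p)$. For $\ell \nmid N_0p$, the operators $T_\ell$ and $\ell\langle \ell \rangle$ act as the trace and determinant of $\mathrm{Frob}_\ell$ in the universal deformation.
\item For a point $x: R_p \rightarrow \calO_E$ with $E/\bbQ_p$ finite, $\Pi_x=\Hom^{\mathrm{cont}}_{R_p}(\tilde{P},E)$ is the Banach representation attached to $x$ by the $p$-adic local Langlands correspondence.
\end{enumerate}
\end{theorem}

If $x$ is potentially Barsotti--Tate of inertial type $1 \oplus \psi$, with $\psi$ of conductor $p^{n+1}$, then $\Pi_x$ contains the smooth principal series attached to its Weil--Deligne representation \cite{bb, be}. This principal series has conductor $p^{n+1}$. Hence $\Pi_x$ has a non-zero vector fixed by the subgroup $K_1(p^{n+1}) \subset \GL_2(\bbZ_p)$ that defines level $\Gamma_1(p^{n+1})$.

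\subsection{Proof of Corollary \ref{main:galois}}
Assume (1). Replacing $f$ by its depletion, we may apply Theorem \ref{main:tilt}. By the Chebotarev density theorem, the traces of $\theta_n(\rho)$ and $\rho_{f_n}$ agree modulo $p^\epsilon$. Their residual representation is absolutely irreducible, so they are isomorphic over $\calO_\bfC/p^\epsilon$ \cite[Th\'eor\`eme 1]{carayol}. The form $f_n$ has weight two, and the powers of $p$ in its level and in the conductor of its nebentypus are both $p^{n+1}$. So $\rho_{f_n}$ is potentially Barsotti--Tate at $p$ of the required type \cite{saito}. This gives (2).

Assume (2). Choose a prime $\ell_0 \geq 5$ with $\ell_0 \nmid N_0p$ and $\ell_0 \not\equiv \pm 1 \bmod p$, and take $N=N_0\ell_0$. Let $\bbT'$ be the $\Lambda$-subalgebra of $\bbT$ generated by the $T_m$ with $m$ prime to $Np$. It maps to $R_{\rhobar}$, and so $\rho$ gives a homomorphism $\lambda: \bbT' \rightarrow \calO_L$. This is $\Lambda$-linear by our assumption on $\det\rho$. We claim that $\lambda$ is moderate.

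Decrease $\epsilon$ so that $\epsilon \leq 1$ and $p^\epsilon$ divides a uniformizer of $\calO$. For large $n$, embed $\calO$ in $\calO_\bfC$ compatibly with $\theta_n|_\bbF$. By (2), there is a point $x: R_p \rightarrow \calO_E \subset \calO_\bfC$ of the type above that agrees modulo $p^\epsilon$ with the map $\lambda_n: R_{\rhobar} \rightarrow \calO_\bfC/p^\epsilon$ classifying $\theta_n(\rho)$. After scaling, a fixed vector in $\Pi_x$ is a surjective $K_1(p^{n+1})$-invariant map $\phi: \tilde{P} \rightarrow \calO_E$. Then $\phi \otimes \lambda_n$ gives an $R_{\rhobar}$-linear and $K_1(p^{n+1})$-invariant map
\[ \tilde{H}_1 \rightarrow \calO_\bfC/p^\epsilon \]
whose image contains $1$. Since $\rhobar$ is irreducible, this map factors through the localization of $H_1(\Gamma_1(N_0p^{n+1}),\bbF)$. That group is a direct summand of $H_1(\Gamma_1(Np^{n+1}),\bbF)$, because the index $\ell_0^2-1$ is prime to $p$. It is therefore killed by $I_n \cap \bbT'$. Hence $v(\lambda(t)) \geq \epsilon e_n$ for $t \in I_n \cap \bbT'$, which proves the claim.

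By Theorem \ref{thm:closure} and the compactness of $\overline{Z}$, the homomorphism $\lambda$ extends to some $z \in \overline{Z}$. If $z$ is not ordinary, then $f_z$ is an eigenform by the proof of Theorem \ref{main:tilt}. If $z$ is ordinary, then $z \in Z$. In that case Proposition \ref{prop:transfer} and Lemma \ref{lemma:classical} give, for large $n$, an eigenform in $M_2(\chi_n)$ whose eigensystem is congruent to $\theta_n \circ z$. It is cuspidal because $\rhobar$ is irreducible, and so $f_z$ is an eigenform by Lemma \ref{lemma:moderate}-(2). In both cases we obtain (1). \qed

\end{document}
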